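# A Donsker theorem and efficiency for maximum likelihood deconvolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonparametric maximum likelihood estimator, without penalty or sieve, for deconvolution on $\mathbb R^d$ with ordinary smooth errors of order $\beta$. Its linear functionals satisfy a central limit theorem at rate $\sqrt n$, uniformly over balls of $L^1$-Besov smoothness $\gamma>\beta+d/2$, and they attain the semiparametric information bound. Every order $\beta$ compatible with a bounded likelihood is covered. The unknown distribution has to satisfy a positivity condition but need not be smooth, and the influence functions need not form a Donsker class. The threshold is sharp: for $\gamma<\beta+d/2$, no estimator with values in the probability measures is $\sqrt n$-consistent for all functionals of smoothness $\gamma$. The proof treats the likelihood equations as an obstacle problem and rests on a Liouville theorem and on commutator estimates.

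## 1 Introduction

Suppose that we observe an independent and identically distributed sample
$$Y_j=X_j+\varepsilon_j,\qquad j=1,\dots,n,$$
in $\mathbb R^d$. The law $\mu$ of $X_j$ is unknown. The error $\varepsilon_j$ is independent of $X_j$ and has a known density $f_\varepsilon$, whose characteristic function $\varphi_\varepsilon$ decays like $|u|^{-\beta}$. We want to estimate the functionals $\theta_\zeta=\int\zeta\,d\mu$.

Without errors, the empirical measure maximizes the likelihood, needs no tuning, and estimates large classes of functionals uniformly and efficiently. With errors, Söhl and Trabs [17] obtained uniform convergence and efficiency for a kernel estimator, which is a signed measure and depends on a bandwidth. The direct counterpart of the empirical measure is the nonparametric maximum likelihood estimator (NPMLE) $\hat\mu$ of Kiefer and Wolfowitz [9]. We prove that it obeys a Donsker theorem and is efficient. We also show that the smoothness required of $\zeta$ cannot be lowered for any estimator that is a probability measure.

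Functionals of the NPMLE in inverse problems have been studied since Groeneboom and Wellner [8]. Efficiency is known for interval censoring [4]. For mixtures, van de Geer [18, 19, 20] gave sufficient conditions in terms of least favourable directions at the estimator and treated exponential and uniform errors. Groeneboom [7] expected efficiency in deconvolution much more generally, and described the integral equations that stand in the way of a proof. For Laplace errors, convergence rates are given in [14, 23]. Scricciolo [15] argues that linear functionals are not regularly estimable in that model. This cannot hold for all functionals, since $(\zeta-\zeta'')(Y_1)$ is bounded and unbiased for $\zeta\in C_c^2$, and we show that the NPMLE is efficient there. With direct observations, uniform limit theorems are known for Sobolev-constrained likelihood estimators [12] and for the Grenander estimator [10, 16]. See also [1] for convex densities. We know of no published efficiency result for the NPMLE with ordinary smooth errors of general order, even for one functional in dimension one.

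The proof does not solve the score equations at $\hat\mu$. It uses the nonnegative gradient function $D$ of the likelihood, which vanishes $\hat\mu$-almost everywhere. The difference between the plug-in estimator and the efficient linear statistic is exactly the integral of $D$ against a commutator of the deconvolution operator, so we need a sharp pointwise bound for $D$. If this bound failed, rescaling at a worst point would produce a bounded nonzero solution of a noise-free obstacle problem. We show that no such solution exists.

Several devices are borrowed. Combining rescaling with a Liouville theorem is classical for elliptic equations [5]. The global estimate refines van de Geer's inequality for convex models [19], and perturbing the truth rather than the estimator goes back to [13, 22]. Tightness is proved frequency by frequency, as in [3]. That smoothed empirical measures may converge over non-Donsker classes is known from [6] and the references there.

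Section 2 states the Donsker theorem, and Section 3 the two optimality results. Sections 4 and 5 contain the proofs. The Appendix fixes the notation for kernels and function spaces.

## 2 Uniform central limit theorem

### 2.1 The estimator

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\psi_h=h^{-d}\psi(\cdot/h)$. The relations $\lesssim$ and $\sim$ hold up to constants that do not depend on $n$, the sample, or the running variables.

**Assumption 1.** The density $f_\varepsilon$ is bounded and $\varphi_\varepsilon\in C^\infty(\mathbb R^d)$. For some $\beta\ge d$ and every multi-index $\alpha$,
$$|\varphi_\varepsilon(u)|\gtrsim\langle u\rangle^{-\beta},\qquad|\partial^\alpha\varphi_\varepsilon(u)|\lesssim\langle u\rangle^{-\beta-|\alpha|}.$$

For $\beta>d$ boundedness is automatic. For $\beta<d$ the displayed bounds force $f_\varepsilon$ to be unbounded, so the likelihood has no finite maximum. The assumption holds for:

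- gamma errors of shape $\beta\ge1$;
- Laplace errors, with $\beta=2$;
- half-normal errors, with $\beta=1$;
- the density proportional to $e^{-|x|}$ on $\mathbb R^d$, with $\beta=d+1$;
- convolutions of these.

Let $A$ and $A^*$ be convolution with $f_\varepsilon$ and $f_\varepsilon(-\cdot)$. They are automorphisms of the Schwartz space $\mathscr S$ and of its dual, and we denote their inverses by $B$ and $B^*$. The observations have law $P$, density $p=A\mu$ and empirical measure $P_n$.

The proof of Lemma 4 shows that $f_\varepsilon$ agrees with a Schwartz function outside each neighbourhood of the origin. We set $f_\varepsilon(0)=\limsup_{x\to0}f_\varepsilon(x)$. The log-likelihood is then vaguely upper semicontinuous on the sub-probability measures, so there is a probability measure
$$\hat\mu\in\operatorname*{argmax}_m P_n\log Am .$$
Any maximizer may be chosen, and probabilities are outer probabilities where necessary. Put $\hat p=A\hat\mu$ and $\hat\theta_\zeta=\int\zeta\,d\hat\mu$. Let $\hat P$ be the law with density $\hat p$.

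With Lebesgue measure $\lambda$, define
$$\pi=P_n/\hat p,\qquad\eta=\lambda-\pi,\qquad D=A^*\eta=1-A^*\pi .$$
Differentiating the likelihood towards point masses gives $D\ge0$, and Fubini's theorem gives $\int D\,d\hat\mu=0$. These are the usual gradient conditions [11]. Thus, for every finite signed measure $m$,
$$0\le D\le1,\qquad D=0\ \ \hat\mu\text{-a.e.},\qquad\int Am\,d\eta=\int D\,dm.\tag{1}$$
Since $D\to1$ at infinity, $\hat\mu$ has compact support. Since $A^*\pi\le1$ and $f_\varepsilon$ is bounded below on some ball, $|\eta|$ has mass $\lesssim1$ on every unit cube.

### 2.2 Statement of the theorem

**Assumption 2.** One of the following holds.

**(A)** The law $\mu$ has a density $f_X$ such that, for some $M,\tau\ge0$,
$$f_X(x)\lesssim\langle x-y\rangle^Mf_X(y),\qquad\int\langle x\rangle^\tau\sqrt{f_X(x)}\,dx<\infty .$$
In this case put $O=\mathbb R^d$.

**(B)** The function $1/\varphi_\varepsilon$ is a polynomial, and on some open set $O$ the law $\mu$ has a density that is locally bounded above and away from zero. In this case put $\tau=M=0$.

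Case (A) allows all errors in Assumption 1 and asks for regular polynomial tails. A polynomial lower bound on $f_X$ is also assumed for efficiency in [17]. Case (B) includes Laplace, exponential and Erlang errors, and assumes nothing about $\mu$ outside $O$. Neither case requires a continuous density.

Let $\Delta_j$, $j\ge0$, be the Littlewood–Paley operators. Fix $\gamma>\beta+d/2$ and $\gamma_c>2\beta$, and consider continuous functions with
$$\|\Delta_j\zeta^s\|_{L^1}\le2^{-j\gamma},\qquad|\Delta_j\zeta^c(x)|\le2^{-j\gamma_c}\langle x\rangle^\tau\qquad(j\ge0).$$
The singular parts $\zeta^s$ thus form the unit ball of $B^\gamma_{1,\infty}$. In case (A), let $\mathcal Z$ consist of all sums $\zeta^s+\zeta^c$. In case (B), let it consist of all $\zeta^s$ supported in a fixed compact subset of $O$. Put $g_\zeta=B^*\zeta$.

**Theorem 1.** *Under Assumptions 1 and 2,*
$$\sqrt n\,(\hat\theta_\zeta-\theta_\zeta)_{\zeta\in\mathcal Z}\xrightarrow{\ \mathcal L\ }\mathbb G\quad\text{in }\ell^\infty(\mathcal Z),$$
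*where $\mathbb G$ is a tight centred Gaussian process with covariance $P(g_\zeta g_{\zeta'})-\theta_\zeta\theta_{\zeta'}$. Moreover, for each $\zeta\in\mathcal Z$,*
$$\hat\theta_\zeta=P_ng_\zeta+o_P(n^{-1/2}).\tag{2}$$

**Example 1 (translation classes).** In case (A) with $\tau=0$, the class $\mathcal Z$ is translation invariant. Let $d=1$, and let $\zeta$ be $x_+^a$ times a smooth cutoff. Then $\zeta\in B^{a+1}_{1,\infty}$, so the convergence is uniform over all translates of $\zeta$ when $a>\beta-1/2$. This is exactly the range in which $g_\zeta\in L^2$. For $a<\beta$ the function $g_\zeta$ is unbounded, and its translates do not form a Donsker class.

**Example 2 (moments).** In case (A), all moments of order at most $\tau$ are covered. For $\tau\ge1$, the mean of $\hat\mu$ equals $\bar Y_n-\mathbb E\varepsilon_1+o_P(n^{-1/2})$.

**Example 3 (Laplace errors).** Let $d=1$ and $f_\varepsilon(x)=e^{-|x|}/2$, so that $g_\zeta=\zeta-\zeta''$. Case (B) applies to normal, uniform or partly discrete $\mu$. It covers Hölder and Sobolev balls of any order above $5/2$ with support in a compact subset of $O$.

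### 2.3 Discussion

Kernel estimators converge over non-Donsker classes only if the bandwidth lies in a suitable window [6, 17]. Theorem 1 shows that positivity of $\hat\mu$ provides the right amount of smoothing by itself. As usual, it gives the limit law of $\sqrt n\sup_\zeta|\hat\theta_\zeta-\theta_\zeta|$ and, through the delta method, of Hadamard differentiable functionals.

The theorem does not contain that of [17]. The latter allows $\beta<1$, where the NPMLE does not exist, and $L^2$-smoothness down to $\beta$, which we address in Theorem 3. Two questions remain open. One is the endpoint $\gamma=\beta+d/2$. The other is a non-polynomial $1/\varphi_\varepsilon$ combined with a light-tailed or compactly supported $\mu$, which includes the boundary problem emphasised in [7].

## 3 Efficiency

Consider the submodels $(1+ta)\mu$ with $a$ bounded and $\int a\,d\mu=0$. Their scores $A(a\mu)/p$ form the tangent space. An estimator is efficient if it is regular and its limit is the optimal one in the convolution theorem [21, Chapter 25].

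**Theorem 2.** *Under Assumptions 1 and 2, the efficient influence function of $\theta_\zeta$ is $g_\zeta-\theta_\zeta$, and $(\hat\theta_\zeta)_{\zeta\in\mathcal Z}$ is efficient in $\ell^\infty(\mathcal Z)$.*

The next result shows that the threshold $\beta+d/2$ is sharp, even for one functional and one fixed distribution.

**Theorem 3.** *Suppose Assumption 1 holds and $0<\gamma<\beta+d/2$. Let $\tilde\mu_n$ be any sequence of estimators with values in the probability measures. Then there are a continuous density $f_X$ satisfying (A) and a function $\zeta\in B^\gamma_{1,\infty}\cap B^\gamma_{\infty,\infty}$ such that $\sqrt n\int\zeta\,d(\tilde\mu_n-\mu)$ is not bounded in probability.*

For $\gamma>\beta$, such a $\zeta$ has bounded $g_\zeta$, so $P_ng_\zeta$ estimates $\theta_\zeta$ at rate $\sqrt n$. Hence the NPMLE does miss some $\sqrt n$-estimable functionals, but so does every other probability measure. This is related to the limits on the plug-in property found by Bickel and Ritov [2]. Their obstruction comes from requiring a minimax rate, and ours from positivity.

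## 4 Proof of the Donsker theorem

Let $\kappa(x)=\langle x\rangle^{-N}$ with $N$ large. Our kernel bounds hold for every large $N$. When a polynomial weight has to be absorbed, we start from a larger exponent. A positive function $W$ is called *moderate* if $W(x)\lesssim\langle x-y\rangle^LW(y)$ for some $L$.

In case (A), $p\sim f_X$ is bounded and moderate. In case (B), $p$ is locally bounded below on $O$. Indeed, $0\in\operatorname{supp}f_\varepsilon$, because otherwise $f_\varepsilon$ would be a Schwartz function.

The kernels $K,k_j,\tilde k_j,\psi^0$ and the weights $w_{q,r}$ are defined in the Appendix. For $0<h\le1$ put
$$R_h=f_\varepsilon-K_h*f_\varepsilon,\qquad\Gamma_h=\sum_{j\ge0:\,2^{-j}\ge h}(2^jh)^\beta\kappa_{2^{-j}}.$$
Summing the series gives
$$\kappa_h+\kappa_h*\Gamma_h\lesssim\Gamma_h\lesssim h^{-d}\min\big\{\kappa(x),\ \langle x/h\rangle^{-d-\beta}\langle x\rangle^{-N+d+\beta+1}\big\}.\tag{3}$$

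**Lemma 4.** *The following hold for $0<h\le1$, as do their analogues for $A^*$ and $B^*$.*

1. *For $\psi\in\mathscr S$ we have $h^\beta|B\psi_h|\lesssim\Gamma_h$.*
2. *We have $|R_h|+|x||\nabla R_h|\lesssim h^\beta\kappa_h$ and $f_\varepsilon+|x||\nabla f_\varepsilon|\lesssim\kappa$.*
3. *If $m_1,m_2\ge0$ have bounded mass on unit cubes and $v=A(m_1-m_2)$, then*
$$|v|+h^\beta\kappa_h*m_1\lesssim\Gamma_h*|v|+h^\beta\kappa_h*m_2 .$$

*Proof.* (1) By (A1), $h^\beta|\Delta_jB\psi_h|\lesssim(2^jh)^\beta\kappa_{2^{-j}}$ for $2^{-j}\ge h$. The remaining blocks sum to $\tilde\psi_h$, with $\tilde\psi$ in a bounded subset of $\mathscr S$.

(2) Write $R_h=\sum_\ell(K_\ell-K_{2\ell})*f_\varepsilon$ with $\ell=h/2,h/4,\dots$. By (A1), the derivative of order $\alpha$ of each term is $\lesssim\ell^{\beta-|\alpha|}\kappa_\ell$. Summation gives smoothness off the origin and the stated bounds. The only exception is the bound on $|R_h|$ for $|x|\le h$ when $\beta=d$, and this follows from the boundedness of $f_\varepsilon$.

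(3) Convolve $\psi^0_h*m_1=\psi^0_h*m_2+(B\psi^0_h)*v$ with $h^\beta\kappa_h$, and use $\kappa_h*\psi^0_h\sim\kappa_h$. This bounds $h^\beta\kappa_h*m_1$. Then use $|v|\le|K_h|*|v|+|R_h|*(m_1+m_2)$. ∎

### 4.1 A global bound

From now on, with $0/0=0$,
$$\nu=\hat\mu-\mu,\qquad v=\hat p-p,\qquad T=\frac v{\hat p+p},\qquad G=\frac{v^2}{\hat p+p},\qquad U=\frac{2T^2}{1+T}.$$
Then $|T|\le1$, $pT^2\le G$ and $|v|\le G+\sqrt{2Gp}$. Moreover $v=2Tp+G$, and $v/\hat p=2T-U$ at the observations. For $|g|\lesssim\langle x\rangle^\tau$ it follows that
$$\int gv\,d\eta=\int gG+P_n(gU)-2(P_n-P)(gT).\tag{4}$$

Let $\mathcal G_c$ be the class of all $g=B^*\zeta^c$. By (A1),
$$|\Delta_jg|\lesssim2^{-j(\gamma_c-\beta)}\langle x\rangle^\tau,\qquad g\in\mathcal G_c.\tag{5}$$

**Lemma 5.** *In case (B), $\int G+\int D\,d\mu=o_P(1)$. In case (A), $\mathcal G_c$ is $P$-Donsker and*
$$\int\langle x\rangle^\tau\big(D\,d\mu+G\,d\lambda+U\,dP_n\big)+\sup_{g\in\mathcal G_c}|(P_n-P)(gT)|=o_P(n^{-1/2}).$$

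*Proof.* We start with case (A). Let $I_k=k+[0,1)^d$ for $k\in\mathbb Z^d$.

**Step 1: Donsker classes.** Call a uniformly bounded class $\mathcal F$ *admissible* if every $\mathcal F1_{I_k}$ is Donsker and
$$\mathbb E\sup_{f\in\mathcal F}\sqrt n\,|(P_n-P)(f1_{I_k})|\lesssim\sqrt{p(k)} .$$
We use three facts from [24].

- A finite bracketing integral gives the Donsker property, and bounds the expected supremum by a multiple of the $L^2(P)$-norm of the envelope (Theorems 2.5.6 and 2.14.2).
- Closed convex hulls, sums and Lipschitz transforms of bounded Donsker classes are Donsker (Theorems 2.10.3 and 2.10.6). By symmetrization and contraction, these operations preserve admissibility, and hence so do products.
- A class with integrable envelope is Donsker if its restrictions to the cells of a partition are Donsker and their expected suprema have a summable bound independent of $n$ (Theorem 2.10.24).

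By the third fact, $W\mathcal F$ is Donsker whenever $\mathcal F$ is admissible and $|W|\lesssim\langle x\rangle^\tau$. By (5), the functions $\langle k\rangle^{-\tau}g$ lie on $I_k$ in a Hölder ball of order above $d/2$. Thus $\langle x\rangle^{-\tau}\mathcal G_c$ is admissible and $\mathcal G_c$ is Donsker.

Next consider the bounded functions $y\mapsto\langle x-k\rangle^Nf_\varepsilon(y-x)$ on $I_k$, indexed by $x\in\mathbb R^d$. They are $O(t)$ if $|x-k|>1/t$. If $x$ varies within distance $t$ of $x_0$, they oscillate by $O(\sqrt t)$ outside $\{|y-x_0|\le2\sqrt t\}$, by Lemma 4(2). Their bracketing numbers are therefore polynomial, uniformly in $k$. Taking mixtures shows that, for every $N$, the following class is admissible: the functions that on each $I_k$ equal $Am_k/p$ for some $m_k\ge0$ with $\kappa*m_k(k)\lesssim p(k)$.

**Step 2: An identity.** Let $W=w_{\tau,r}$ with $r\ge1$, and put
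$$Q=A(W\nu)-Wv,\qquad\mathcal E=\int W(D\,d\mu+G\,d\lambda+U\,dP_n)<\infty .$$
By (1), $\int A(W\nu)\,d\eta=-\int WD\,d\mu$. Hence (4) gives
$$\mathcal E=2(P_n-P)(WT)-\int Q\,d\eta.\tag{6}$$
With $\bar\kappa=\sum_{i\ge0}2^{-i}\kappa_{2^{-i}}$, and constants independent of $r$,
$$|Q|\lesssim r^{-1}W\,\kappa*(\hat\mu+\mu)\ \text{ everywhere},\qquad|Q|\lesssim r^{-1}W\,\bar\kappa*|v|\ \text{ a.e.}\tag{7}$$
The first bound is immediate from (A2). For the second, write $Q=-\sum_iAS_i$ with
$$S_i=(Bk_i)*(Wv)-W\,(Bk_i)*v .$$
By (A1) and (A2), $|S_i|\lesssim r^{-1}2^{i(\beta-1)}W\,\kappa_{2^{-i}}*|v|$. Since $W$ is band-limited, $AS_i=(A\tilde k_i)*S_i$, which gains the factor $2^{-i\beta}$.

**Step 3: Absorption.** Let $E$ be the union of the cubes with $\kappa*\hat\mu(k)\le Lp(k)$. Lemma 4(3) gives $\kappa*\hat\mu\lesssim p+\kappa*G$. For large $L$, the remaining cubes therefore satisfy $Lp(k)<\kappa*\hat\mu(k)\lesssim\kappa*G(k)$. Summing over them, and using (7) and $|\eta|(I_k)\lesssim1$, we get
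$$P(W1_{E^c})\lesssim\mathcal E/L,\qquad\Big|\int_{E^c}Q\,d\eta\Big|\lesssim\mathcal E/r .$$
Also, whenever $|g|\le W$,
$$|(P_n-P)(gT1_{E^c})|\le2P(W1_{E^c})+|(P_n-P)(W1_{E^c})|.\tag{8}$$

Put $q=1_EQ/p$, so that $|q|\lesssim LW/r$. Since $p/\hat p=1-2T+U$ at the observations,
$$\int_EQ\,d\eta=(P_n-P)\big(q(2T-1)\big)+2P(qT)-P_n(qU).$$
The last term is $O(L\mathcal E/r)$. By (7) and the Cauchy–Schwarz inequality,
$$P|qT|\lesssim r^{-1}\int W\Big(\bar\kappa*G+\sqrt{G\,(\bar\kappa*G)}\Big)\lesssim\mathcal E/r .$$
Choose first $L$ and then $r$ large. Then (6) yields
$$\mathcal E\lesssim|(P_n-P)(WT1_E)|+|(P_n-P)(W1_{E^c})|+|(P_n-P)(q(2T-1))| .$$

The function $T$ is a Lipschitz transform of $\hat p/p$. By Step 1, applied to $\hat\mu$ and to $W\hat\mu/W(k)$, the three functions on the right range over fixed Donsker classes. Thus $\mathcal E=O_P(n^{-1/2})$. Consequently they tend to zero in $P$-measure, in probability. They are bounded by a multiple of $W\in L^2(P)$, so they also tend to zero in $L^2(P)$. Asymptotic equicontinuity now gives $\mathcal E=o_P(n^{-1/2})$. The same argument for $gT1_E$, together with (8), bounds the supremum over $\mathcal G_c$.

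In case (B), (1) and (4) with $g=1$ give $\int D\,d\mu+\int G\le2(P_n-P)T$. On $\{|y|\le1/t,\ p\ge t\}$, the function $T$ ranges over a Donsker class, by the bracketing argument of Step 1. The complement has arbitrarily small probability and $|T|\le1$. Hence $(P_n-P)T=o_P(1)$. ∎

### 4.2 Pointwise bounds

Let $\delta=(\log n/n)^{1/(2\beta+d)}$ and note that $\delta^{2\beta}=o(n^{-1/2})$. By Lemma 5 there are numbers $\sigma'=\sigma'_n$ such that
$$\int G+\int D\,d\mu\le\sigma'\tag{9}$$
with probability tending to one. Here $\sigma'=o(n^{-1/2})$ in case (A) and $\sigma'=o(1)$ in case (B).

In case (A), choose $\sigma=o(n^{-1/2})$ with $\sigma'+\delta^{2\beta}=o(\sigma)$, and set
$$\omega=p,\qquad\Omega=\{p\ge\delta^{2\beta}\},\qquad e=\delta^\beta/\sqrt p+\sigma/p,\qquad\mathcal K=\mathbb R^d .$$
In case (B), take any compact $\mathcal K\subset O$ and a bounded open $\Omega\supset\mathcal K$ with $\bar\Omega\subset O$. Set $\omega=1$, $e=\delta^\beta$ and $\sigma=\delta^{2\beta}$.

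**Proposition 6.** *With probability tending to one, $|v|\lesssim\omega e$ and $D\lesssim e^2$ on $\mathcal K$. In case (A) we also have $\kappa*\hat\mu\lesssim p+\sigma$.*

#### 4.2.1 The stochastic error

Put $\Pi=1_\Omega P_n/p$ and $\xi=\Pi-1_\Omega\lambda$.

**Lemma 7.** *With probability tending to one,*
$$|K_\delta*\xi|+\delta^{-\beta}|R_\delta(-\cdot)*\xi|\lesssim\delta^\beta/\sqrt\omega\quad\text{on }\mathbb R^d.\tag{10}$$

*Proof.* Let $|\Psi|\lesssim\kappa_\delta$. Then $\Psi*\xi(x)$ is a centred average of $n$ independent variables with variance $\lesssim\delta^{-d}/\omega(x)$ and size $\lesssim\delta^{-d-\beta}/\sqrt{\omega(x)}$. By Bernstein's inequality it is $\lesssim\delta^\beta/\sqrt{\omega(x)}$, outside an event whose probability is any prescribed negative power of $n$.

The bound (10) holds deterministically where $p(x)<n^{-3}$ in case (A), and where $|x|>n$ in case (B). The remaining set is covered by polynomially many balls of radius $n^{-2}$. For either kernel $\Psi$ in (10), let $\Psi^+(y)$ and $\Psi^-(y)$ be its supremum and infimum over the ball of radius $n^{-2}$ around $y$. By Lemma 4(2),
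$$|\Psi^\pm|\lesssim\kappa_\delta,\qquad\int(\Psi^+-\Psi^-)\lesssim\delta^{-d}/n\le\delta^{2\beta}.$$
On a ball with centre $x_0$ we have $|\Psi*\xi|\le\max_\pm|\Psi^\pm*\xi(x_0)|+\int(\Psi^+-\Psi^-)$. A union bound finishes the proof. ∎

#### 4.2.2 A Liouville theorem

**Lemma 8.** *Let $a\in C^\infty(\mathbb R^d\setminus\{0\})$ satisfy $a(-u)=\overline{a(u)}$, $|a(u)|\gtrsim|u|^\beta$ and $|\partial^\alpha a(u)|\lesssim|u|^{\beta-|\alpha|}$. Let $B_\infty$ and $B_\infty^*$ be the Fourier multipliers with symbols $a$ and $\bar a$. Suppose that:*

- *$V,f\in L^\infty$, with $f$ bounded below by a positive constant;*
- *$F\ge0$ is bounded and continuous;*
- *$m\ge0$ is a tempered measure with $Fm=0$;*
- *for all band-limited $\psi\in\mathscr S$,*
$$\psi*(m-f)=(B_\infty\psi)*V,\qquad\psi*V=(B_\infty^*\psi)*F.\tag{11}$$

*Then $V=0$, $F=0$ and $m=f$.*

*Proof.* In this proof, $k_j=K_{2^{-j}}-K_{2^{1-j}}$ and $\tilde k_j=\sum_{|i-j|\le3}k_i$ for all $j\in\mathbb Z$. By (A1), $|B_\infty k_j|\lesssim2^{j\beta}\kappa_{2^{-j}}$, and $B_\infty\psi\in L^1$ for $\psi$ as in (11). Taking $\psi=\psi^0$ shows that $m$ has bounded mass on unit cubes.

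Let $w=w_{-d-1/2,\,r}$, which is integrable, and put
$$S_j=(B_\infty k_j)*(wV)-w\,(B_\infty k_j)*V .$$
For $h=2^{-J}$, the two equations in (11) give
$$\int wV\,(K_h*V)=\int F\,\big((B_\infty K_h)*(wV)\big)=\int Fw\,K_h*(m-f)+\sum_{j\le J}\int FS_j .$$
Let $J\to\infty$. Since $F$ is continuous and $Fm=0$, dominated convergence gives
$$\int w\,(V^2+fF)=\sum_{j\in\mathbb Z}\int FS_j.\tag{12}$$

If $2^{-j}\le r$, then (A2) gives
$$|S_j|\lesssim2^{j\beta}(2^jr)^{-1}\,w\;\kappa_{2^{-j}}*|V|.\tag{13}$$
If $\ell=2^{-j}>r$, then $\kappa_\ell*w\lesssim(r/\ell)^d\langle x/\ell\rangle^{-d-1/2}\lesssim(\ell/r)^{1/2}w$. In both cases $|S_j|\lesssim2^{j\beta}(2^jr)^{-1/2}w$. As $\beta>1/2$,
$$\sum_{j\le0}\int F|S_j|\lesssim r^{-1/2}\int wF .$$

For $j\ge1$, the spectrum of $S_j$ lies in $\{2^{j-2}\le|u|\le2^{j+2}\}$, so $\int FS_j=\int(\tilde k_j*F)S_j$. The second equation in (11), with $\psi=(B^*_\infty)^{-1}\tilde k_j$, gives $|\tilde k_j*F|\lesssim2^{-j\beta}\kappa_{2^{-j}}*|V|$. Together with (13),
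$$\Big|\int FS_j\Big|\lesssim2^{-j}r^{-1}\int w\,(\kappa_{2^{-j}}*|V|)^2\lesssim2^{-j}r^{-1}\int wV^2 .$$
Thus (12) implies $\int w(V^2+F)\lesssim r^{-1/2}\int w(V^2+F)<\infty$. For large $r$ this forces $V=F=0$, and then $m=f$ by (11). ∎

#### 4.2.3 Proof of Proposition 6

We show that (9) and (10) imply the claim deterministically for large $n$. Define
$$s=\max\{|v|/\omega,\sqrt D\}^{1/\beta}.$$
We have to bound $s^\beta/e$ on $\mathcal K$.

**Step 1: Choice of a point.** Apply Lemma 4(3) to $(\hat\mu,\mu)$ with $A$, and to $(\pi,\lambda)$ with $A^*$. By (3) and (9),
$$\frac{|v|}\omega+D\lesssim h^{-d}\Big(\frac{\sigma'}\omega+\sqrt{\frac{\sigma'}\omega}\Big)+h^\beta,\qquad0<h\le1,\tag{14}$$
on $\mathbb R^d$ in case (A) and on $\Omega$ in case (B). In case (A) we have used $\kappa(x-y)\lesssim f_X(y)/p(x)$. In case (B) we have used that $\Gamma_h$ has mass $O(h^\beta)$ outside a fixed ball. In case (A), the same argument with $h=1$ gives $|v|+\kappa*\hat\mu\lesssim p+\sigma$.

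Suppose that $\sup_{\mathcal K}s^\beta/e\to\infty$ along a sequence of sample sizes and of samples satisfying (9) and (10).

*Case (A).* The supremum is finite for each $n$. Choose $t=t_n$ at which at least half of it is attained. Then $s(x)^\beta\lesssim\langle x-t\rangle^Ms(t)^\beta$. Wherever $p\le\sigma$ we have $s^\beta\lesssim\sigma/p\le e$. Hence eventually $p(t)>\sigma$, and (14) gives $s(t)\to0$.

*Case (B).* By (14), $c_n=(\sup_\Omega s)^{1/2}\to0$. Take $x_n\in\mathcal K$ with $s(x_n)/\delta\to\infty$. Choose $t=t_n\in\Omega$ that maximizes $s(x)-c_n|x-x_n|$ up to an error $s(x_n)/2$. Then
$$s(t)\ge s(x_n)/2,\qquad|t-x_n|\le c_n,\qquad s(x)\le2s(t)+c_n|x-t|\ \text{ on }\Omega .$$
Outside $\Omega$ we have $s(x)\lesssim1\lesssim|x-t|$.

In both cases $\rho=s(t)$ satisfies
$$\rho\to0,\qquad e(t)/\rho^\beta\to0,\qquad\delta/\rho\to0 .$$
Moreover, for large $n$, a ball of fixed radius $r_0$ around $t$ lies in $\Omega$, and $|v|\le p/2$ on this ball.

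**Step 2: Rescaling.** For a function $g$ put $g^\sharp(x)=g(t+\rho x)$. For a measure, let $\sharp$ denote the corresponding image measure multiplied by $\rho^{-d}$. Define
$$V_n=\frac{v^\sharp}{p(t)\rho^\beta},\quad F_n=\frac{D^\sharp}{\rho^{2\beta}},\quad m_n=\frac{\hat\mu^\sharp}{p(t)},\quad f_n=\frac{\mu^\sharp}{p(t)},\quad\eta_n=\frac{\eta^\sharp}{\rho^\beta},\quad\xi_n=\frac{\xi^\sharp}{\rho^\beta}.$$
Let $B_n$ have the symbol $a_n(u)=\rho^\beta/\varphi_\varepsilon(u/\rho)$. Then
$$B_nV_n=m_n-f_n,\qquad B_n^*F_n=\eta_n,\qquad F_nm_n=0,\qquad|V_n(0)|+F_n(0)\gtrsim1.\tag{15}$$

In case (A), Step 1, Lemma 4(1) and (3) give, for $\psi\in\mathscr S$,
$$|V_n|+F_n\lesssim\langle\rho x\rangle^{2M},\qquad|B_n\psi|+|B_n^*\psi|\lesssim\langle x\rangle^{-d-\beta}\langle\rho x\rangle^{-2M}.\tag{16A}$$
In case (B), the $a_n$ are polynomials with bounded coefficients, so
$$|V_n|+F_n\lesssim\langle x\rangle^{2\beta},\qquad B_n\psi\text{ and }B_n^*\psi\text{ are bounded in }\mathscr S.\tag{16B}$$
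In both cases $|V_n|+F_n\lesssim1$ and $f_n\sim1$ on balls whose radii tend to infinity.

Call a sequence of measures *tame* if its total variation on the unit ball around $x$ is bounded by a fixed polynomial in $|x|$. The $f_n$ are tame. In case (B) this uses that $\rho^{-1}\lesssim|x|$ when $|x|\ge r_0/\rho$. The identity $\psi^0*m_n=\psi^0*f_n+(B_n\psi^0)*V_n$ and (16) show that the $m_n$ are tame too.

Pass to a subsequence along which:

- $V_n\to V$ and $F_n\to F$ weakly$^*$ on every ball;
- $m_n\to m$ and $f_n\to f$ vaguely;
- $a_n\to a$ in $C^\infty_{\rm loc}(\mathbb R^d\setminus\{0\})$.

Then $V,F\in L^\infty$, $F\ge0$ and $f\sim1$, and $a$ is as in Lemma 8. By tameness, convolutions of these sequences with $K_h$ or $\kappa_h$ converge locally uniformly for fixed $h$. By Lemma 4(2),
$$|V_n-K_h*V_n|\lesssim h^\beta\kappa_h*(m_n+f_n),\qquad0<h\le1.\tag{17}$$

**Step 3: The noise disappears.** Put $R^n_h(x)=\rho^{d-\beta}R_{h\rho}(-\rho x)$, so that $|R_h^n|\lesssim h^\beta\kappa_h$. By (10),
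$$|K_{\delta/\rho}*\xi_n|+|R^n_{\delta/\rho}*\xi_n|\le o(1)\langle x\rangle^M.\tag{18}$$
A band-limited $\psi\in\mathscr S$ eventually equals $\psi*K_{\delta/\rho}$, so $|\psi*\xi_n|\le o(1)\langle x\rangle^M$. Such functions are dense in $\mathscr S$. Hence the nonnegative measures $\Pi^\sharp=(1_\Omega\lambda)^\sharp+\rho^\beta\xi_n$ are tame and converge vaguely to $\lambda$.

Let $\eta_n'=\eta_n+\xi_n$. Near $t$ we have $\eta+\xi=(v/\hat p)\Pi$, which means
$$\eta_n'=\frac{p(t)}{\hat p^\sharp}\,V_n\,\Pi^\sharp\quad\text{on }\{|x|<r_0/\rho\}.\tag{19}$$
Outside this ball, $\rho^{-1}\lesssim|x|$, and $|\eta|^\sharp$ has mass $\lesssim\rho^{-d}$ on unit balls. Therefore $\eta_n'$ is tame.

Near $t$ we have $|p-K_h*p|\lesssim h^\beta p(t)$ and $|\nabla K_h*p|\lesssim p(t)/h$ for every $h\le1$. Together with the bound on $V_n$, this gives $\hat p^\sharp/p(t)\to1$ locally uniformly. For $\psi\in C_c$, (17) now gives
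$$\limsup_n\Big|\int\psi\,d\eta'_n-\int\psi\,(K_h*V)\Big|\lesssim h^\beta\int|\psi|\;\kappa_h*(m+f)=O(h^\beta).$$
Letting $h\to0$ shows that $\eta'_n\to V$ vaguely. Convolve the first two equations of (15) with a band-limited $\psi\in\mathscr S$. By (16) and tameness we may pass to the limit, and we obtain (11).

**Step 4: The contradiction.** We have $F_n-K_h*F_n=R_h^n*\eta_n'-R^n_h*\xi_n$. For fixed $h$, the second term tends to zero locally uniformly, by (18) and the identity
$$R^n_h=R^n_h*K_{\delta/\rho}+R^n_{\delta/\rho}-K_h*R^n_{\delta/\rho}.$$
By (19), $|\eta_n'|\lesssim\Pi^\sharp$ on balls whose radii tend to infinity. Hence, for every $r$,
$$\limsup_n\ \sup_{|x|\le r}|F_n-K_h*F_n|\lesssim h^\beta .$$
Thus $F$ is continuous and $F_n\to F$ locally uniformly. In particular, $Fm=0$.

Lemma 8 gives $V=F=0$ and $m=f$. So $F_n(0)\to0$, and (17) gives $\limsup_n|V_n(0)|\lesssim h^\beta$ for every $h$. This contradicts the last relation in (15). ∎

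### 4.3 The commutator

Let $m$ be $\mu$ or $\hat\mu$. For continuous $b$ with $|b|\lesssim\langle x\rangle^\tau$, define the distribution
$$S(b,m)=B(b\,Am)-b\,m .$$

**Lemma 9.**

1. *If $S(b,m)\in L^1$, then $\int b\,Am\,d\eta=\int Db\,dm+\int D\,S(b,m)$. In particular,*
$$\int b\,d(\hat P-P_n)=\int D\,S(b,\hat\mu).\tag{20}$$
2. *If $b$ has spectrum in $\{|u|\le2^{j+1}\}$ and $W$ is moderate, then*
$$\int W\,|S(b,m)|\lesssim2^{j\beta}\int W\,(\kappa*m)\,|b| .$$
3. *In case (A), if such a $b$ satisfies $|b|\le\langle x\rangle^\tau$, then $|S(b,\mu)|\lesssim2^{j\beta}\langle x\rangle^\tau f_X$.*

*Proof.* (1) For almost every $y$,
$$AS(b,m)(y)=\int f_\varepsilon(y-x)\big(b(y)-b(x)\big)\,m(dx).$$
Both sides are continuous, because $f_\varepsilon$ is bounded and is continuous off the origin. So the identity holds everywhere, including at the observations. Now apply (1).

(2) and (3). Write $S(b,m)=\sum_{i\ge0}S_i$, where
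$$S_i(x)=\int(Bk_i)(x-y)\big(b(y)-b(x)\big)\,Am(y)\,dy .$$
Let $\kappa'=\langle\cdot\rangle^{-N'}$ with $N'$ much larger than $N$. Since $Am\lesssim\kappa*m$ and $\kappa*m$ is moderate,
$$|S_i|\lesssim2^{i\beta}(\kappa*m)\big(\kappa'_{2^{-i}}*|b|+|b|\big).$$
We use this bound for $i\le j+3$.

For $i>j+3$, the spectral condition on $b$ allows us to replace $Am$ by $\tilde k_i*Am$, which is $O(2^{-i\beta}\kappa'_{2^{-i}}*m)$. Also, $b=K_{2^{-j-1}}*b$ implies
$$|b(y)-b(x)|\lesssim2^j|x-y|\,\langle2^j(x-y)\rangle^{N'}\,\kappa'_{2^{-j}}*|b|(x).$$
Hence
$$|S_i|\lesssim2^{j-i}\,(\kappa'_{2^{-j}}*|b|)\,(\kappa'_{2^{-i}}*m).$$
Summing over $i$ gives (3). For (2), integrate against $W$ and use $\kappa_{2^{-j}}*\kappa_{2^{-i}}\lesssim2^{jd}\kappa\le2^{j\beta}\kappa$. ∎

### 4.4 The smooth part

This subsection concerns case (A). Let $g=B^*\zeta^c$, and split $\hat p=p+v$:
$$\int\zeta^c\,d\nu-(P_n-P)g=\int g\hat p\,d\eta=\int gp\,d\eta+\int gv\,d\eta .$$
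We have $S(g,\mu)=\sum_jS(\Delta_jg,\mu)$. Since $\gamma_c>2\beta$, (5) and Lemma 9(3) give $|S(g,\mu)|\lesssim\langle x\rangle^\tau f_X$. By Lemma 9(1), the first term on the right is $O(\int\langle x\rangle^\tau D\,d\mu)$. The second is given by (4). Lemma 5 therefore yields
$$\sup_{\zeta^c}\Big|\int\zeta^c\,d\nu-(P_n-P)B^*\zeta^c\Big|=o_P(n^{-1/2}).$$
As $\mathcal G_c$ is Donsker, the smooth part of the process is asymptotically tight and satisfies (2).

### 4.5 The singular part

In case (A) put $\chi=1$. In case (B) take $\chi\in C_c^\infty(O)$ equal to one on the supports of all $\zeta\in\mathcal Z$, and put $\mathcal K=\operatorname{supp}\chi$. We claim that on the event of Proposition 6, for all $j\ge0$,
$$\|\Delta_j(\chi(\hat P-P_n))\|_\infty\lesssim2^{j\beta}\sigma,\tag{21}$$
$$\|\Delta_j(\chi v)\|_\infty\lesssim\sigma+\min\Big\{\delta^\beta,\ \|\Delta_j(\chi(P_n-P))\|_\infty+2^{j\beta}\delta^{2\beta}\Big\}.\tag{22}$$
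To prove this, apply (20) with $b=\chi\,k_j(x-\cdot)$.

*Case (A).* We have $D\lesssim\min\{1,e^2\}$, and this weight is moderate uniformly in $n$. By Lemma 9(2),
$$|\Delta_j(\hat P-P_n)(x)|\lesssim2^{j\beta}\min\{1,e(x)^2\}\,(p(x)+\sigma).$$
The right side is $\lesssim2^{j\beta}\delta^{2\beta}$ if $\delta^\beta\sqrt{p(x)}\ge\sigma$, and it is $\lesssim2^{j\beta}\sigma$ otherwise. Moreover, $|\Delta_jv(x)|\lesssim\delta^\beta\sqrt{p(x)}+\sigma$. These bounds give (21) and (22).

*Case (B).* Here $B$ is a differential operator, so $S(b,\hat\mu)$ is supported in $\mathcal K$. By Lemma 9(2),
$$\|S(b,\hat\mu)\|_1\lesssim\sum_i2^{i\beta}\|\Delta_ib\|_1\lesssim2^{j\beta}.$$
On $\mathcal K$ we have $D\lesssim\delta^{2\beta}$ and $|v|\lesssim\delta^\beta$. The claim follows.

Now fix $\gamma'$ with $d/2<\gamma'<\min\{\gamma-\beta,\beta\}$. For $2^j\le1/\delta$ and $r\ge2$, Rosenthal's inequality, integrated over $\mathbb R^d$, gives
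$$\mathbb E\|\Delta_j(\chi(P_n-P))\|_r^r\lesssim(2^{jd}/n)^{r/2}+(2^{jd}/n)^{r-1}\lesssim(2^{jd}/n)^{r/2}.$$
By (A3), the expected supremum norm is $\lesssim2^{jd(1/2+1/r)}n^{-1/2}$. Choose $r$ with $d/2+d/r<\gamma'$.

For $2^j\le1/\delta$ we have $2^{j\beta}\delta^{2\beta}\le2^{j\gamma'}\delta^{\beta+\gamma'}$. For $2^j>1/\delta$ we have $\delta^\beta\le2^{j\gamma'}\delta^{\beta+\gamma'}$. Since $\delta^{\beta+\gamma'}=o(n^{-1/2})$, (22) gives
$$\Lambda_n:=\sqrt n\,\sup_{j\ge0}2^{-j\gamma'}\|\Delta_j(\chi v)\|_\infty=O_P(1).$$

Let $g=B^*\zeta^s$. By (A1), $\|\Delta_jg\|_1\lesssim2^{-j(\gamma-\beta)}$. Also $g=\chi g$ and $\int\zeta^s\,d\nu=\int gv$. With $g^J=\chi\sum_{j\le J}\Delta_jg$,
$$\int gv-(P_n-P)g^J=\sum_{j\le J}\int g\;\Delta_j(\chi(\hat P-P_n))+\sum_{j>J}\int(\Delta_jg)\,\big(\tilde k_j*(\chi v)\big).$$
By (21), for each fixed $J$,
$$\sup_{\zeta^s}\sqrt n\,\Big|\int\zeta^s\,d\nu-(P_n-P)g^J\Big|\lesssim o_P(1)+2^{-J(\gamma-\beta-\gamma')}\Lambda_n.\tag{23}$$

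The functions $g^J$ lie in a bounded subset of the Sobolev space $H^d$. Such a set is Donsker, by the central limit theorem in the Hilbert space $H^{-d}$. So (23) approximates the singular part uniformly by asymptotically tight processes, and it is itself asymptotically tight [24, Theorem 1.5.6].

Finally, (A3) and the boundedness of $p$ give $\|g-g^J\|_{L^2(P)}\lesssim2^{-J(\gamma-\beta-d/2)}$. With (23) and Chebyshev's inequality, this proves (2) for $\zeta^s$. Together with Section 4.4, we have asymptotic tightness on $\mathcal Z$ and the expansion (2). The latter identifies the finite-dimensional limits, and Theorem 1 follows. ∎

## 5 Proof of the lower bounds

### 5.1 The information bound

Along $(1+ta)\mu$, the functional $\theta_\zeta$ is affine in $t$ with slope
$$\int\zeta a\,d\mu=P\Big[(g_\zeta-\theta_\zeta)\,\frac{A(a\mu)}p\Big].$$
The $g_\zeta$ are bounded in $L^2(P)$, so the parameter is differentiable as a map into $\ell^\infty(\mathcal Z)$. We show that $g_\zeta-\theta_\zeta$ lies in the closure of the tangent space.

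Let $\psi\in C_c^\infty(O)$. Then $B\psi$ has a bounded density with respect to $\mu$. In case (A) this holds because $B\psi\in\mathscr S$ and $f_X\gtrsim\langle x\rangle^{-M}$. In case (B) it holds because $B\psi\in C_c^\infty(O)$. Since $\int B\psi=\int\psi$, the choice $a\mu=B\psi-\mu\int\psi$ defines a submodel, and its score is $\psi/p-P(\psi/p)$.

The functions $\psi/p$ are dense in $L^2(O,P)$, and $g_\zeta$ vanishes outside $O$. Hence $g_\zeta-\theta_\zeta$ is the efficient influence function. An estimator that is asymptotically linear in the efficient influence function is efficient [21, Lemma 25.23]. Coordinatewise efficiency together with convergence to a tight limit gives efficiency in $\ell^\infty(\mathcal Z)$ [21, Theorem 25.48]. Thus Theorem 2 follows from Theorem 1. ∎

### 5.2 The smoothness threshold

**Step 1: Reduction to a locally uniform statement.** Let $f_*=\langle x\rangle^{-2d-1}$. Let $\mathcal D$ be the set of continuous densities $f$ for which $f/f_*$ is bounded above and away from zero, with the metric $\|(f-f')/f_*\|_\infty$. It is an open subset of a complete metric space, and its elements satisfy (A) with $\tau=0$. Let $\mathcal B$ be the Banach space $B^\gamma_{1,\infty}\cap B^\gamma_{\infty,\infty}$, and put
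$$Z_n(f,\zeta)=\sqrt n\,\Big|\int\zeta\,d\tilde\mu_n-\int\zeta f\Big| .$$

Suppose that Theorem 3 fails. Then the sets
$$\Big\{(f,\zeta):\ \sup_n\mathbb P_f\big(Z_n(f,\zeta)>k\big)\le1/10\Big\},\qquad k\in\mathbb N,$$
cover $\mathcal D\times\mathcal B$. They are closed, because $\mathbb P_f$ is continuous in total variation and $Z_n$ is continuous uniformly in the data. By Baire's theorem, one of them contains a product of two balls. Taking differences in $\zeta$, we find $f_0\in\mathcal D$ and $k$ such that
$$\mathbb P_f\big(Z_n(f,\zeta)>2k\big)\le1/5\tag{24}$$
for all $n$, all $f$ near $f_0$, and all $\zeta$ near $0$.

**Step 2: A family of alternatives.** Let $h=n^{-b}$ with $1/(2\beta+d)<b<1/(2\gamma)$. Take $0\ne\psi\in C_c^\infty((0,1)^d)$ with $\int\psi=0$. For $i\in\mathbb Z^d\cap[0,1/h]^d$, put $\psi^{(i)}=\psi(\cdot/h-i)$ and $q_i=h^\beta B\psi^{(i)}$. Then $\int q_i=0$, and Lemma 4(1) and (3) give
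$$\sum_i|\partial^\alpha q_i|\lesssim h^{-|\alpha|}f_*.\tag{25}$$
For signs $z=(z_i)$, set
$$q_z=\sum_iz_iq_i,\qquad f_z=f_0+cq_z,\qquad\zeta_z=ch^\gamma q_z .$$
By (25), the bound (24) applies to $(f_z,\zeta_z)$ for a small fixed $c>0$.

The function $\Psi=\sum_iz_i\psi^{(i)}$ satisfies $\|\Psi\|_2\sim1$ and $\|\Psi\|_{H^1}\sim1/h$. By interpolation, $\|\Psi\|_{H^\beta}\gtrsim h^{-\beta}$. Hence $\|q_z\|_2^2\ge c_1>0$.

**Step 3: The signs cannot be learned.** Give $z$ the uniform prior. The observations have density $Af_0+ch^\beta\sum_iz_i\psi^{(i)}$, and the $\psi^{(i)}$ have disjoint supports. Under the posterior, the $z_i$ are therefore independent, with log-odds
$$L_i=\sum_{j=1}^n\log\frac{Af_0+ch^\beta\psi^{(i)}}{Af_0-ch^\beta\psi^{(i)}}(Y_j).$$
Given $z$, each summand is $O(h^\beta)$, and its mean and variance are $O(h^{2\beta+d})$. As $nh^{2\beta+d}\to0$ polynomially, Bernstein's inequality gives $\max_i|L_i|\to0$ in probability.

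Let $m_i=\int q_i\,d\tilde\mu_n-\int q_if_0$. Because $\tilde\mu_n$ is a probability measure, (25) gives $\sum_i|m_i|\lesssim1$. Conditionally on the data, couple $z$ with independent fair signs $z'$ so that $\mathbb P(z_i\ne z_i'\mid Y)\le|L_i|$. Then $\sum_i(z_i-z'_i)m_i\to0$ in probability, while $\sum_iz_i'm_i\le0$ with probability at least $1/2$. So, with probability at least $1/2-o(1)$,
$$Z_n(f_z,\zeta_z)=c\sqrt n\,h^\gamma\,\Big|c\|q_z\|_2^2-\sum_iz_im_i\Big|\ge\tfrac12c^2c_1\sqrt n\,h^\gamma .$$
The right side tends to infinity, which contradicts (24). This proves Theorem 3. ∎

## Appendix: Kernels and function spaces

Write $\mathcal Ff(u)=\int e^{iu\cdot x}f(x)\,dx$. The spectrum of $f$ is the support of $\mathcal Ff$. Fix an even real $K\in\mathscr S$ with $\mathcal FK=1$ on $\{|u|\le1\}$ and $\mathcal FK=0$ on $\{|u|\ge2\}$. Put
$$k_0=K,\qquad k_j=K_{2^{-j}}-K_{2^{1-j}}\ \ (j\ge1),\qquad\tilde k_j=\sum_{i\ge0,\ |i-j|\le3}k_i,\qquad\Delta_jf=k_j*f .$$
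The Besov space $B^\gamma_{r,\infty}$ has the norm $\sup_j2^{j\gamma}\|\Delta_jf\|_r$.

If $\mathcal F\psi$ is supported in $\{|u|\lesssim1/h\}$ and $|\partial^\alpha\mathcal F\psi|\lesssim c\,h^{|\alpha|}$ for all $\alpha$, then integration by parts gives
$$|\partial^\alpha\psi|\lesssim c\,h^{-|\alpha|}\kappa_h.\tag{A1}$$
In particular, $|Ak_j|\lesssim2^{-j\beta}\kappa_{2^{-j}}$ and $|Bk_j|\lesssim2^{j\beta}\kappa_{2^{-j}}$. We also use $\kappa_h*\kappa_\ell\lesssim\kappa_{\max(h,\ell)}$, which holds for every $N>d$.

Fix $\psi^0\in\mathscr S$ with $\psi^0\ge0$, $\int\psi^0=1$ and spectrum in $\{|u|\le1/4\}$. For $q\in\mathbb R$ and $r\ge1$, the weight $w=w_{q,r}=(\psi^0*\langle\cdot\rangle^q)(\cdot/r)$ has spectrum in the same ball. Uniformly in $r$,
$$w\sim\langle\cdot/r\rangle^q,\qquad|w(y)-w(x)|\lesssim\frac{|x-y|}r\,\Big\langle\frac{x-y}r\Big\rangle^{|q|}\,w(x).\tag{A2}$$

Finally, if $f$ has spectrum in $\{|u|\le2^{j+1}\}$, Young's inequality gives
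$$\|f\|_{r'}\lesssim2^{jd(1/r-1/r')}\|f\|_r,\qquad1\le r\le r'\le\infty.\tag{A3}$$
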